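\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dhsq}{\operatorname{H}^2}
\newcommand{\opt}{\operatorname{OPT}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\LC}{\mathcal{LC}}

\title{Density estimation for Hellinger beyond one dimension:\\
log-concave mixtures at the minimax rate in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
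\maketitle

\begin{abstract}
We study computationally efficient density estimation in $\R^d$, for fixed $d$. For every $d\ge3$, we give a polynomial-time algorithm that learns an arbitrary mixture of $k$ log-concave densities from $n$ samples to squared Hellinger error $\tO((k/n)^{2/(d+1)})$. This is the minimax rate in both $k$ and $n$, up to logarithmic factors. The algorithm needs no separation or conditioning assumptions, and it loses only an absolute constant factor under misspecification. To our knowledge, efficient estimators with the optimal rate for these mixtures were previously known only on the real line.

The algorithm is an instance of a general greedy recipe for minimum-distance estimation, in which the test sets may depend on the current estimate. The same recipe learns piecewise polynomials on an arbitrary unknown partition into $t$ simplices at the near-optimal rate $\tO(t/n)$. It also gives the optimal dependence on $n$, with a polynomial dependence on $k$, for planar log-concave mixtures and for Gaussian mixtures with arbitrary covariances.
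\end{abstract}

\section{Introduction}
In density estimation, we observe $n$ independent samples from an unknown density $f$ and must return an accurate estimate $\hat f_n$. We would like an estimator that attains the minimax rate, can be computed efficiently, and degrades gracefully when the model is wrong. We measure accuracy as follows.

\begin{definition}[Squared Hellinger distance]
For non-negative integrable functions $p,q$ on $\R^d$, let $\dhsq(p,q)=\frac12\int(\sqrt p-\sqrt q)^2$.
\end{definition}

\paragraph{What is known on the line?}
A central model is the class $\LC_k$ of mixtures of $k$ log-concave densities. It allows each of $k$ sub-populations to be Gaussian, exponential, uniform on a convex set, and so on. For $d=1$, this class is well understood. \citet{chan} and \citet{adls} learn it efficiently in total variation distance. Recently, \citet{cl} obtained squared Hellinger error $\tO((k/n)^{4/5})$ in near-linear time. These works approximate the mixture by a piecewise polynomial and then search for a good partition into intervals.

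\paragraph{What breaks in higher dimensions?}
Both steps do. First, the search uses dynamic programming or the merging of neighboring intervals. In $\R^d$, approximating even one convex body optimally calls for thin cells of unknown orientation, to which neither method applies. Second, a mixture does not have a small partition. For example, $k$ crossing slabs create about $k^d$ cells, so an estimator that pays for every cell has the wrong dependence on $k$.

Maximum likelihood is near-optimal and computable for a single log-concave density \citep{ks,kdr,axelrod}, but the likelihood is unbounded once $k\ge2$. The general methods that handle mixtures take exponential time \citep{bbs,abm}. In this work, we ask whether the optimal rate for multivariate log-concave mixtures is attainable in polynomial time.

\subsection{Our Results}
Our main result answers this question affirmatively in every fixed dimension $d\ge3$. Below, $f$ is an arbitrary density, $\lesssim$ hides an absolute constant, and $\tO$ hides a factor $C_d\log^{C_d}(n/\delta)$.

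\begin{theorem}\label{thm:lc}
Let $d\ge3$. There is an algorithm that takes $k$, $\delta$ and $n$ samples from a density $f$ on $\R^d$, runs in time $C_d\,(k^dn)^{C}$ for an absolute constant $C$, and outputs $\hat f_n$ such that with probability $1-\delta$,
\[
\dhsq(f,\hat f_n)\lesssim\inf_{f_\theta\in\LC_k}\dhsq(f,f_\theta)+\tO\left(\left(\frac kn\right)^{2/(d+1)}\right).
\]
\end{theorem}

Up to logarithmic factors, no estimator has a better rate, for any $1\le k\le n$ (Appendix~\ref{app:lower}). The components may overlap, and may have arbitrary weights, scales and aspect ratios. Note also that the exponent of $n$ in the running time does not depend on $d$.

Our second result carries the piecewise polynomial method to $\R^d$. A \emph{cell} is an intersection of at most $d+1$ open or closed halfspaces, such as a simplex. Let $\mathcal P_{t,r}$ be the class of densities that agree with a polynomial of degree at most $r$ on each part of some partition of $\R^d$ into at most $t$ cells. The polynomial is taken to be zero on cells that are unbounded or have no volume.

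\begin{theorem}\label{thm:poly}
Fix $d\ge1$ and $r\ge0$. There is an algorithm that takes $t$, $\delta$ and $n$ samples from a density $f$ on $\R^d$, runs in time $n^{O_{d,r}(1)}$, and outputs $\hat f_n$ such that with probability $1-\delta$,
\[
\dhsq(f,\hat f_n)\lesssim\inf_{f_\theta\in\mathcal P_{t,r}}\dhsq(f,f_\theta)+\tO\left(\frac tn\right).
\]
Here the constants in $\tO$ may also depend on $r$.
\end{theorem}

The partition need not be axis-aligned or hierarchical. Our methods also cover planar log-concave mixtures, and the class $\mathcal G_k$ of mixtures of $k$ Gaussians with arbitrary covariances.

\begin{corollary}\label{cor:more}
Each of the following is attained with probability $1-\delta$ in time $n^{O_d(1)}$.
\begin{enumerate}
\item[(a)] For $d=2$: $\ \dhsq(f,\hat f_n)\lesssim\inf_{f_\theta\in\LC_k}\dhsq(f,f_\theta)+\tO\big(\min\{(k^4/n)^{2/3},(k/n)^{1/2}\}\big)$.
\item[(b)] For every $d$: $\ \dhsq(f,\hat f_n)\le\tO\big(\inf_{f_\theta\in\mathcal G_k}\dhsq(f,f_\theta)+k^d/n\big)$.
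\end{enumerate}
\end{corollary}

Together with \citet{cl}, this shows that for every fixed $d$ and $k$, the minimax rate for $\LC_k$ is attainable in polynomial time up to logarithmic factors. For $d\ge2$, the bounds of Corollary~\ref{cor:more} do not have the optimal dependence on $k$. All our estimators are improper, and our running times are polynomial rather than near-linear.

\subsection{Our Techniques}
Our starting point is the $\mathcal H_1$ distance of \citet{cl}. It compares an estimate $g$ with the empirical distribution $f_n$ through the largest value of $(\sqrt{f_n(A)}-\sqrt{g(A)})^2$ over single intervals $A$. They show that if $g$ is a piecewise polynomial with few pieces, then single intervals are enough to certify that $g$ is accurate. Single simple sets are easy to search over in $\R^d$ too. The difficulty is that we cannot keep $g$ in a structured class.

\paragraph{Tests that depend on the estimate.}
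We drop all geometric requirements on $g$, and compensate by using tests such as $A=Q\cap\{g\le\tau\}$, where $Q$ is a simple set. The algorithm repeatedly rescales $g$ on the test that most increases the likelihood. When no step helps much, $g$ agrees with the data on every test, in the $\mathcal H_1$ sense. We show that this happens after a number of steps comparable to the number of parameters of the target. The estimate is then too simple to have overfit.

\paragraph{Certifying a mixture one component at a time.}
If $g$ is far from the target $h$, then the statistic $\min(h/g,3)$ is larger on the data than it should be. This statistic is subadditive in $h$. We may therefore bound it separately for each level set of each component, and the way that components cross never enters the analysis. We majorize each convex level set by a combination of sinusoids supported on thin plates. For $d\ge3$, the total cost of this expansion matches the minimax rate.

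\paragraph{Overview of the paper.}
Section~\ref{sec:recipe} gives the general recipe and proves Theorem~\ref{thm:poly}. Section~\ref{sec:lc} proves Theorem~\ref{thm:lc}. Appendix~\ref{app:disc} is a discussion, Appendices~\ref{app:plane} and~\ref{app:gauss} complete the proof of Corollary~\ref{cor:more}, and Appendix~\ref{app:lower} gives the lower bound.

\subsection{Related work}
\textit{Efficient density estimation in fixed dimension.} \citet{dls} learn histograms on axis-aligned boxes in total variation distance, with near-optimal samples and near-linear time. \citet{de} give efficient estimators for densities that are stable under small shifts. For convex regression, \citet{kp} obtain an efficient minimax estimator by testing a candidate on simplices, which is close in spirit to Theorem~\ref{thm:poly}.

\textit{Log-concave density estimation.} For one component and $d\ge2$, the minimax rate is $n^{-2/(d+1)}$ up to logarithmic factors. The maximum likelihood estimator attains it \citep{ks,kdr} and is computable in polynomial time \citep{axelrod}. Our use of convex level sets follows \citet{carpenter} and \citet{kdr}. In particular, the latter work showed that in high dimension, a global discrepancy bound over convex sets already gives the optimal rate. For mixtures, the usual method is the EM heuristic \citep{css}.

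\textit{Greedy fitting and multicalibration.} Building a density by greedy multiplicative updates is an old idea \citep{fss,dps}. \citet{lb} analyze greedy additive updates for mixtures, assuming bounded likelihood ratios. Testing a hypothesis on its own level sets is the idea behind multicalibration \citep{hkrr}, which \citet{grsw} apply to density ratios. Our contribution to this scheme is an analysis that is sharp enough to give minimax rates, and that remains valid under misspecification.

\textit{Approximating convex bodies.} Lemma~\ref{lem:convex} combines covers by Macbeath regions (e.g., \citealp{afm}), the projection argument of \citet{dudley}, the parabolic scaling of curvelets \citep{cd}, and $\ell_1$ bounds on Fourier coefficients in the style of \citet{barron}.

\subsection{Preliminaries}
We work in the randomized real-RAM model with elementary functions. We write $|A|$ for volume, $g(A)=\int_Ag$, and $\lesssim_d$ when the constant depends on $d$. Our algorithms use up to three independent batches of $O(n)$ samples and fail with probability $O(\delta)$; rescaling $n$ and $\delta$ gives the stated results. Since $\dhsq\le1$ between densities, we may assume that the stated rates are below $1$. In particular $k,t\le n$, and the logarithmic factors in our proofs are at most $n$.

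Measures $\mu,\nu$ are \emph{$\gamma$-close on $A$} if $(\sqrt{\mu(A)}-\sqrt{\nu(A)})^2\le\gamma$. This implies
\begin{equation}\label{eq:close}
|\nu(A)-\mu(A)|\le2\sqrt{\gamma\mu(A)}+\gamma .
\end{equation}
By the triangle inequality in $L^2$, functions $p,q\ge0$ are $2\dhsq(p,q)$-close on every set, and $\dhsq(f,g/\!\int g)\le4\dhsq(f,g)$ for any density $f$.

\textbf{Uniform convergence.} We use the relative Vapnik--Chervonenkis inequality.

\begin{fact}[implied by Theorem 5.1 of \citealp{bbl}]\label{fact:vc}
Suppose a family of sets cuts out at most $S$ subsets from any $2n$ points. Then with probability $1-\delta$, the measures $f_n$ and $f$ are $\frac4n\ln(8S/\delta)$-close on every set in the family.
\end{fact}

\textbf{From sets to functions.} The next lemma plays the role that the reverse data processing inequality of \citet{pjl} plays for \citet{cl}.

\begin{lemma}\label{lem:layer}
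Let $\mu,\nu$ be finite measures on $U$, and let $\varphi:U\to[-b,b]$ with $b\ge1$. Suppose $\mu,\nu$ are $\gamma$-close on $\{\varphi>s\}$ and $\{\varphi<-s\}$ for all $s>0$. Then for all $\lambda>0$ and $s_0\in(0,1]$,
\[
\Big|\int\varphi\,d(\nu-\mu)\Big|\le\lambda\int\varphi^2d\mu+\gamma\Big(\frac{\ln(b/s_0)}{\lambda}+2b\Big)+s_0\big(\mu(U)+\nu(U)\big).
\]
\end{lemma}
\begin{proof}
Write $\varphi=\int_0^b(\one_{\varphi>s}-\one_{\varphi<-s})\,ds$. The levels $s<s_0$ contribute at most the last term. For either set $A$ at a level $s\ge s_0$, \eqref{eq:close} gives $|\nu(A)-\mu(A)|\le2\lambda s\mu(A)+\gamma/(2\lambda s)+\gamma$. Now integrate, using $\int_0^b2s\,\mu(|\varphi|>s)\,ds=\int\varphi^2d\mu$.
\end{proof}

\section{Greedy minimum-distance estimates for Hellinger}\label{sec:recipe}
The recipe has two ingredients, both chosen independently of the samples that it is run on. The first is an \emph{envelope}: a function $G\ge0$ with finite mass $W=\int G\ge1$. We write $\Omega=\{G>0\}$. The second is a \emph{test family} $\cB$ of subsets of $\R^d\times(0,\infty)$. If $g$ is positive on $\Omega$, then each $B\in\cB$ defines the set
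\[
B[g]=\{x\in\Omega:(x,g(x))\in B\}.
\]
For a target $h\ge0$ and a set $U\subseteq\Omega$, define
\[
\psi=\min(h/g,3)-1,\qquad\Delta_U=\int_U(\psi h-h+g).
\]
The integrand equals $(h-g)^2/g$ where $h\le3g$, and $h+g$ elsewhere. Consequently,
\begin{equation}\label{eq:delta}
\int_U(\sqrt h-\sqrt g)^2\le\Delta_U,\qquad\int_U\psi^2(h+g)\le4\Delta_U .
\end{equation}

\begin{definition}[Testable targets]\label{def:test}
A function $h$ is \emph{$(M,\eps)$-testable} by $\cB$ if the following holds for all $g$ with $0<g\le G$ on $\Omega$, all $U\subseteq\Omega$ and all $\gamma>0$. Whenever a probability measure $\nu$ is $\gamma$-close to $g$ on $U\cap B[g]$ for every $B\in\cB$,
\begin{equation}\label{eq:test}
\int_U\psi\,d\nu-\int_U(h-g)\le\tfrac12\Delta_U+M\gamma+\eps .
\end{equation}
\end{definition}

For $\nu=h$ the left side equals $\Delta_U$. So a function $g$ that is far from $h$ must fail some test.

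\textbf{The algorithm.} Let $\Lambda=\ln(n^3W)$. We maintain a function with $e^{-\Lambda}G\le g\le G$. Let $U_g=\{x\in\Omega:g\le G/2\}$ and $V_g=\Omega\setminus U_g$. A \emph{move} chooses
\[
A\in\{U_g\cap B[g]:B\in\cB\}\cup\{V_g\},\qquad\theta\in\Theta=\{0\}\cup\{\pm2^{-j}:1\le j\le\log_2(4n)\},
\]
and replaces $g$ by $(1+\theta\one_A)g$, clipped pointwise to $[e^{-\Lambda}G,G]$. The objective and its Monte Carlo approximation are
\[
\ell(g)=\int_\Omega\ln\frac gG\,df_n-\int g,\qquad
\hat\ell(g)=\int_\Omega\ln\frac gG\,df_n-\frac Wm\sum_{j=1}^m\frac{g(Y_j)}{G(Y_j)} .
\]
Given a parameter $M\ge1$, let $T=\lceil CM\Lambda^3\rceil$ for a large absolute constant $C$.
\begin{enumerate}
\item Draw reference points $Y_1,\dots,Y_m$ from $G/W$, and set $g_0=G$.
\item For $i=0,\dots,T-1$, obtain $g_{i+1}$ from $g_i$ by a move that maximizes $\hat\ell$. Record the gain $\gamma_i=\hat\ell(g_{i+1})-\hat\ell(g_i)\ge0$.
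\item Output $\hat f_n=g_i/\int g_i$ for the index $i$ with the smallest gain.
\end{enumerate}
To perform a step, it is enough to list the subsets that $\cB$ cuts out from the at most $n+m$ points $(x,g_i(x))$, where $x\in\Omega$ is a sample or a reference point. The output is represented by its list of moves. This lets us evaluate $g_i$, estimate its mass, and sample from $\hat f_n$ by rejection from $G/W$.

\begin{theorem}\label{thm:recipe}
Suppose $\cB$ cuts out at most $N^D$ subsets from any $N\ge2$ points, where $D\ge1$. Let $h\le G/4$ be $(M,\eps)$-testable by $\cB$. Then for a suitable $m=(nWMD\ln(2/\delta))^{O(1)}$, with probability $1-2\delta$,
\[
\dhsq(f,\hat f_n)\lesssim\dhsq(f,h)+\eps+\frac{MD\Lambda^5+\Lambda\ln(1/\delta)}n .
\]
\end{theorem}

\begin{proof}
Write $\opt=\dhsq(f,h)$.

\emph{Step 1: uniform convergence.} Call $g$ \emph{reachable} if it arises from $G$ by at most $T$ moves. Fix $N$ points of $\Omega$. The values of $g$ on these points determine at most $(N^D+1)|\Theta|$ possibilities for the values after one move. So reachable functions have at most $((N^D+1)|\Theta|)^T$ vectors of values on these points.

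Consider the sets $\{x\in\Omega:a(x)>s\}$ and $\{x\in\Omega:a(x)<s\}$, where $s\in\R$, the functions $g,g'$ are reachable, and $a$ is one of $g/G$, $\ln(g'/g)$ and $\psi\one_{U_g}$. Since $h$ and $G$ are fixed, these sets cut out at most $(nN)^{O(TD)}$ subsets from $N$ points. By Fact~\ref{fact:vc}, with probability $1-\delta$, the measures $f_n$ and $f$ are $\kappa$-close on all of them, where
\[
\kappa=C_0\,\frac{TD\ln n+\ln(1/\delta)}n\ge\frac Mn .
\]
Apply Fact~\ref{fact:vc} to the reference points as well, and integrate over the level sets of $g/G\in[0,1]$. For $m$ as stated, with probability $1-\delta$ we get $|\hat\ell(g)-\ell(g)|\le n^{-3}$ for all reachable $g$. We condition on both events.

\emph{Step 2: a small gain implies agreement on the tests.} Fix $i<T$, and let $g=g_i$, $U=U_g$, $V=V_g$ and $\gamma=8\gamma_i+24/n^2$. We claim that $f_n$ and $g$ are $\gamma$-close on every $U\cap B[g]$, and that $\sqrt{g(V)}\le\sqrt{f_n(V)}+\sqrt\gamma$.

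Consider a move with $A\subseteq U$, or with $A=V$ and $\theta\le0$. Let $a=f_n(A)$ and $b=g(A)$. The upper clip is inactive. The lower clip only increases the first term of $\ell$, and it adds mass at most $e^{-\Lambda}W=n^{-3}$. Since $\ln(1+\theta)\ge\theta-\theta^2$ for $|\theta|\le\frac12$, the greedy choice gives
\[
\gamma_i+3n^{-3}\ge\theta(a-b)-\theta^2a .
\]
We may assume $a\ne b$. Let $z=|a-b|/(a+b)$, so that $(\sqrt a-\sqrt b)^2\le z^2(a+b)$. If $z<1/n$, then $b\le3a\le3$ and $z^2(a+b)\le4/n^2$. Otherwise, choose $\theta\in\Theta$ with the sign of $a-b$ and with $z/4\le|\theta|\le z/2$. The right side above is then at least $|\theta||a-b|/2\ge z^2(a+b)/8$. This proves the claim, since for $V$ only the case $a<b$ is needed.

\emph{Step 3: agreement on the tests implies small error.} Write $\Delta=\Delta_U$. By definition,
\begin{equation}\label{eq:split}
\Delta=\Big[\int_U\psi\,df_n-\int_U(h-g)\Big]+\int_U\psi\,d(f-f_n)+\int_U\psi\,(h-f).
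\end{equation}
By Step 2 and testability, the bracket is at most $\Delta/2+M\gamma+\eps$. From \eqref{eq:delta}, $|\psi|\le2$ and $f\le2h+2(\sqrt f-\sqrt h)^2$, we have $\int_U\psi^2f\le8\Delta+16\opt$. Lemma~\ref{lem:layer} with $\mu=f$, $\lambda=1/64$ and $s_0=1/n$ then bounds the second term by $\Delta/8+O(\opt+\kappa\ln n)$. By Cauchy--Schwarz, the third term is at most
\[
\sqrt{2\opt}\,\Big(2\int_U\psi^2(h+f)\Big)^{1/2}\le\sqrt{2\opt\,(24\Delta+32\opt)}\le\Delta/8+O(\opt).
\]
Substituting into \eqref{eq:split} gives $\Delta\lesssim M\gamma+\eta$, where $\eta=\opt+\eps+\kappa\ln n$.

On $V$ we have $h\le G/4\le g/2$. By Steps 1 and 2,
\[
\sqrt{g(V)}\le\sqrt{h(V)}+\sqrt{2\opt}+\sqrt\kappa+\sqrt\gamma,
\]
and therefore $g(V)\lesssim\gamma+\eta$. Both $g$ and $h$ vanish off $\Omega$, so $2\dhsq(h,g)\le\Delta+g(V)$. Using $M/n^2\le\kappa$, we conclude that
\begin{equation}\label{eq:err}
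\dhsq(f,g_i)\lesssim M\gamma_i+\eta\qquad\text{for every }i<T .
\end{equation}

\emph{Step 4: some gain is small.} Let $\Gamma_i=\sum_{j=i}^{T-1}\gamma_j$. On $\Omega$ let $u=\ln(g_T/g_i)$, so that $|u|\le\Lambda$. The inequality $e^u-1-u\ge u^2/(2+|u|)$ gives
\[
\Gamma_i-2n^{-3}\le\ell(g_T)-\ell(g_i)\le\int_\Omega u\,d(f_n-g_i)-\frac1{2+\Lambda}\int_\Omega u^2g_i .
\]
By Step 1, $f_n$ and $g_i$ are $(2\kappa+4\dhsq(f,g_i))$-close on the level sets of $u$. Apply Lemma~\ref{lem:layer} with $\mu=g_i$, $\lambda=1/(2+\Lambda)$ and $s_0=e^{-\Lambda}$. The quadratic terms cancel, and by \eqref{eq:err},
\[
\Gamma_i\lesssim\Lambda^2\big(\kappa+\dhsq(f,g_i)\big)\lesssim\Lambda^2(M\gamma_i+\eta).
\]
Suppose that $\gamma_i>\eta/M$ for all $i<T$. Then $\Gamma_{i+1}=\Gamma_i-\gamma_i\le(1-c/(M\Lambda^2))\Gamma_i$ for an absolute constant $c>0$. Also $\Gamma_0\le W$, because $\hat\ell(G)=-W$ and $\hat\ell\le0$. Our choice of $T$ then forces $\gamma_{T-1}=\Gamma_{T-1}<1/n\le\eta/M$, a contradiction. So the smallest gain is at most $\eta/M$, and \eqref{eq:err} gives $\dhsq(f,\hat f_n)\lesssim\eta$.
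\end{proof}

\subsection{Applications}
To apply Theorem~\ref{thm:recipe} we need an envelope of polynomial mass, although we have no bounds on the locations or scales of the components. As in sample compression \citep{compress}, a few samples suffice to locate each component roughly.

Call $h_j\ge0$ an \emph{$R$-bump} if it vanishes outside a convex body $K_j$ and $|K_j|\sup h_j\le R\int h_j$. Take a batch of $n_0\ge d+1$ samples. For each tuple $x_0,\dots,x_d$ of distinct samples, form the \emph{box}
\[
P=\Big\{x_0+\sum_{i=1}^da_i(x_i-x_0):\max_i|a_i|\le C_dR^d\Big\}.
\]
Almost surely all boxes have positive volume. With $C_d$ and then $C_d'$ sufficiently large, define
\begin{equation}\label{eq:env}
G=R_1\sum_P\frac{\one_P}{|P|},\qquad R_1=C_d'R^{d^2+1},\qquad\text{so that}\quad W\le R_1n_0^{d+1}.
\end{equation}

\begin{lemma}\label{lem:box}
Let $h=\sum_{j=1}^kh_j$ be a sum of $R$-bumps with $\int h\le1$. With probability $1-\delta$ there is a set of indices $J$ such that
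\[
\sum_{j\notin J}\int h_j\le32\dhsq(f,h)+O_d\Big(\frac{k\ln(2k/\delta)}{n_0}\Big),
\]
and each $j\in J$ has a box $P_j\supseteq K_j$ with $|P_j|\lesssim_dR^{d^2}|K_j|$. In particular, $|P_j|\sup h_j\le\frac{R_1}4\int h_j$ for $j\in J$, and $\sum_{j\in J}(\sup h_j)\one_{P_j}\le G/4$.
\end{lemma}
\begin{proof}
Let $w_j=\int h_j$ and $\tilde h_j=h_j\min(f/h,1)\le f$. If $\int\tilde h_j<w_j/2$, then Cauchy--Schwarz gives $\int h_j(1-f/h)_+^2\ge w_j/4$. Since $\int h(1-f/h)_+^2\le8\dhsq(f,h)$, such indices have total weight at most $32\dhsq(f,h)$. Discard them, along with those for which $w_j<8(d+1)\ln(k(d+1)/\delta)/n_0$. Let $J$ consist of the rest.

Fix $j\in J$. By John's theorem, choose affine coordinates in which $\Ball(1)\subseteq K_j\subseteq\Ball(d)$. For a small $c_d>0$, any slab of half-width $c_d/R$ meets $K_j$ in volume at most $|K_j|/(4R)$, and so has $h_j$-mass at most $w_j/4$. The rest of $K_j$ therefore has $f$-mass at least $w_j/4$.

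Split the samples into $d+1$ groups of size $\lfloor n_0/(d+1)\rfloor$. Pick $x_0\in K_j$ from the first group. From each later group, pick $x_i\in K_j$ at distance at least $c_d/R$ from a hyperplane through $x_0,\dots,x_{i-1}$. Each pick fails with probability at most $\delta/(k(d+1))$. The resulting simplex lies in $K_j$ and has volume $\gtrsim_dR^{-d}|K_j|$. By Cramer's rule, each coordinate $|a_i|$ of a point of $K_j$ is the volume of a simplex in $K_j$ divided by this volume. So the box of $x_0,\dots,x_d$ contains $K_j$, and its volume is at most $d!\,(2C_dR^d)^d|K_j|$.
\end{proof}

Next, we observe that targets defined piecewise are testable.

\begin{lemma}\label{lem:piece}
Let $C_1,\dots,C_t$ be disjoint sets covering $\Omega$. Suppose that for all $i$ and all $\tau>0$, the family $\cB$ contains $\{(x,y):x\in C_i,\ y<\tau h(x)\}$ and $\{(x,y):x\in C_i,\ y>\tau h(x)\}$. Then $h$ is $(O(t\Lambda),2/n)$-testable.
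\end{lemma}
\begin{proof}
Since $\psi g\le h-g$, the left side of \eqref{eq:test} is at most $\int_U\psi\,d(\nu-g)$. Within $U\cap C_i$, each of the sets $\{\psi>s\}$ and $\{\psi<-s\}$ is empty or has the form $U\cap B[g]$. Apply Lemma~\ref{lem:layer} on each $U\cap C_i$, with $\mu=g$, $\lambda=1/8$ and $s_0=1/(nW)$. By \eqref{eq:delta}, the bounds sum to at most $\Delta_U/2+O(t\Lambda\gamma)+2/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix $f_\theta\in\mathcal P_{t,r}$. Its non-zero pieces are $R$-bumps with $R=O_{d,r}(1)$, by John's theorem and the equivalence of norms on polynomials. Apply Lemma~\ref{lem:box} with $n_0=n$, and let $h$ be $f_\theta$ with the pieces outside $J$ set to zero. Then $h\le G/4$ and $\dhsq(f,h)\lesssim\dhsq(f,f_\theta)+\tO(t/n)$.

Let $\cB$ consist of the sets $\{x\in C,\ y<q(x)\}$ and $\{x\in C,\ y>q(x)\}$, over all cells $C$ and all polynomials $q$ of degree at most $r$. Whether a point belongs to such a set is determined by the signs of $d+2$ affine functions of its $O_{d,r}(1)$ parameters. So $D=O_{d,r}(1)$, and we can list the subsets cut out from $N$ points in time $N^{O_{d,r}(1)}$ by enumerating the faces of a hyperplane arrangement. Now apply Lemma~\ref{lem:piece} and Theorem~\ref{thm:recipe} on a fresh batch.
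\end{proof}

\section{Learning mixtures of log-concave densities}\label{sec:lc}
We prove Theorem~\ref{thm:lc} in three components. We allow $d\ge2$, and set
\[
\alpha=\max\{(d-1)/2,\,1\},\qquad\eps=(k/n)^{1/(1+\alpha)}.
\]
Thus $\eps=(k/n)^{2/(d+1)}$ for $d\ge3$, and $\eps=(k/n)^{1/2}$ for $d=2$.

\subsection{Component 1: a small dictionary for convex sets}
For each power of two $\rho\in[\eps,2]$, fix a $\rho$-net of $[0,1]^d$ of size $O_d(\rho^{-d})$ and a $\sqrt\rho$-net of the unit sphere of size $O_d(\rho^{-(d-1)/2})$. For $x_0$ and $e$ in these nets, define the \emph{plate}
\[
Q=\{x\in[-1,2]^d:\ |x-x_0|\le4\sqrt\rho,\ \ |\langle x-x_0,e\rangle|\le4\rho\},\qquad|Q|\lesssim_d\rho^{(d+1)/2}.
\]
An \emph{atom} is a function $a=\one_Q\cos\langle\xi,x\rangle$ or $a=\one_Q\sin\langle\xi,x\rangle$, where $Q=Q_a$ is a plate, $\xi\in\mathbb Z^d$ and $|\xi|\le\eps^{-2}$. There are $O_d(\eps^{-4d})=O_d(n^8)$ atoms.

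\begin{lemma}\label{lem:convex}
For every convex set $K\subseteq[0,1]^d$ there is a combination of atoms $F=\sum_ac_aa$ such that $F\ge\one_K$ everywhere, and
\[
\int F-|K|\lesssim_d\eps,\qquad\sum_a|c_a|\lesssim_d\eps^{-\alpha},\qquad\sum_a|c_a|\sqrt{|Q_a|}\lesssim_d\eps^{(1-\alpha)/2}\ln(2/\eps).
\]
\end{lemma}

\begin{proof}
Let $K^+\subseteq[-1,2]^d$ be the closed $\eps$-neighborhood of $K$, so that $|K^+|-|K|\lesssim_d\eps$. For $x$ in its interior, let $\rho(x)\le3/2$ be the distance from $x$ to $\partial K^+$. Define the truncated Macbeath region
\[
E_x=(K^+-x)\cap(x-K^+)\cap\Ball\big(2\sqrt{\rho(x)}\big).
\]
This is a symmetric convex body containing $\Ball(\rho(x))$. If $y=x+v/2$ with $v\in E_x$, then $y=\frac12x+\frac12(x+v)$ and $x=\frac23y+\frac13(x-v)$, where $x\pm v\in K^+$. By convexity,
\begin{equation}\label{eq:slow}
\tfrac12\rho(x)\le\rho(y)\le\tfrac32\rho(x)\quad\text{and}\quad\tfrac12E_x\subseteq E_y\subseteq\tfrac32E_x\qquad\text{for }y\in x+\tfrac12E_x .
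\end{equation}
Hence if $x+\frac12E_x$ meets $x'+\frac12E_{x'}$, then $E_x\subseteq3E_{x'}$.

Choose a maximal set of points $x_i\in K$ for which the bodies $x_i+\frac1{20}E_i$ are disjoint, where $E_i=E_{x_i}$. This set is finite, because $\rho(x_i)\ge\eps$. By maximality and the last observation, the bodies $x_i+\frac15E_i$ cover $K$. By the same observation and a comparison of volumes, each body $x_i+\frac12E_i$ meets only $O_d(1)$ others.

\emph{Counting the regions.} Fix a power of two $\rho\le2$. We claim that
\begin{equation}\label{eq:count}
\#\{i:\rho/2<\rho(x_i)\le\rho\}\lesssim_d\rho^{-(d-1)/2}.
\end{equation}
By \eqref{eq:slow}, the corresponding disjoint bodies $x_i+\frac1{20}E_i$ lie in $Z=\{x:\rho/4\le\rho(x)\le2\rho\}$. For $x$ in the $i$th body, John's theorem shows that the polar of $E_x$ has volume $|E_x^\circ|\gtrsim_d1/|E_i|$. So the count is $\lesssim_d\int_Z|E_x^\circ|\,dx$. For $x\in Z$, let
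\[
S_x=(K^+-x)^\circ+\Ball(\rho^{-1/2}).
\]
The polar of an intersection is the convex hull of the polars, so $E_x^\circ\subseteq S_x-S_x$. Any convex body satisfies $|S-S|\le\binom{2d}d|S|$ \citep{rs}. It therefore suffices to bound
\[
\int_Z|S_x|\,dx=\rho^{-d}\,\big|\{(x,y):x\in Z,\ y\in x+\rho S_x\}\big| .
\]
Take such a pair, with $y=x+\rho\xi$. Then $|y-x|\le6$, so $y$ ranges over a set of volume $O_d(1)$. Let $z$ be the point of $K^+$ nearest to $y$. Since $\langle x-z,y-z\rangle\le0$,
\[
|x-z|^2\le\rho\langle z-x,\xi\rangle\le\rho+\sqrt\rho\,|x-z|,
\]
and so $|x-z|\le2\sqrt\rho$. Thus for fixed $y$, the point $x$ lies in the convex body $K^+\cap(z+\Ball(2\sqrt\rho))$, within distance $2\rho$ of its boundary. That body has surface area $O_d(\rho^{(d-1)/2})$, so these points $x$ occupy volume $O_d(\rho^{(d+1)/2})$. This proves \eqref{eq:count}.

\emph{A partition of unity.} Choose linear maps $L_i$ with $L_i\Ball(1)\subseteq E_i\subseteq L_i\Ball(\sqrt d)$. By mollifying, choose smooth $\phi_i:\R^d\to[0,1]$ that equal $1$ on $x_i+\frac14E_i$ and vanish outside $x_i+\frac12E_i$, such that the derivatives of $\phi_i\circ L_i$ up to order $d+2$ are $O_d(1)$. Let $\chi_i=\phi_i\prod_{j<i}(1-\phi_j)$. Then
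\[
\one_K\le\sum_i\chi_i=1-\prod_i(1-\phi_i)\le\one_{K^+}.
\]
Only $O_d(1)$ of the factors of $\chi_i$ differ from $1$ on $x_i+\frac12E_i$, and their bodies are comparable to $E_i$. So $\chi_i\circ L_i$ also has derivatives $O_d(1)$ up to order $d+2$. Consequently,
\[
|\widehat{\chi_i}(\xi)|\lesssim_d|\det L_i|\,(1+|L_i^\top\xi|)^{-d-2}.
\]
Since $\|L_i\|\lesssim1$, comparison with an integral gives $\sum_{\xi\in\mathbb Z^d}|\det L_i|(1+|L_i^\top\xi|)^{-d-1}\lesssim_d1$. Since $E_i\supseteq\Ball(\eps)$, we also have $|L_i^\top\xi|\ge\eps|\xi|/\sqrt d$.

Expand $\chi_i$ in a Fourier series of period $2\pi$, and let $p_i$ be the part with $|\xi|\le\eps^{-2}$. By the last two bounds, the coefficients of $p_i$ have absolute sum $O_d(1)$, and $|p_i-\chi_i|\le C_d\eps$ on $[-1,2]^d$.

\emph{Placing the regions in plates.} Suppose $\rho/2<\rho(x_i)\le\rho$. Let $e$ be the unit vector from $x_i$ toward its nearest point of $\partial K^+$. Every $v\in E_i$ has $|v|\le2\sqrt\rho$ and $|\langle v,e\rangle|\le\rho$. Rounding $x_i$ and $e$ to the nets therefore gives a plate $Q_i\supseteq x_i+E_i$ at scale $\rho$. Set
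\[
F=\sum_i\one_{Q_i}\,(p_i+C_d\eps).
\]
Then $\one_K\le F\le\one_{K^+}+2C_d\eps\sum_i\one_{Q_i}$. By \eqref{eq:count}, with sums over the powers of two in $[\eps,2]$,
\[
\sum_i|Q_i|\lesssim_d\sum_\rho\rho,\qquad\sum_i1\lesssim_d\sum_\rho\rho^{-(d-1)/2},\qquad\sum_i\sqrt{|Q_i|}\lesssim_d\sum_\rho\rho^{-(d-3)/4}.
\]
These give the three stated bounds, in order.
\end{proof}

\subsection{Component 2: log-concave mixtures are testable}\label{sec:testable}
Fix $f_\theta=\sum_{j=1}^kw_j\pi_j\in\LC_k$, with each $\pi_j$ upper semicontinuous. We first truncate the components. If a log-concave density $\pi$ has maximum $b$, then $|\{\pi\ge b/e\}|\le e/b$. Dilating about a mode and using log-concavity gives $|\{\pi\ge be^{-s}\}|\le es^d/b$ for $s\ge1$. Summing over levels, $\pi$ has mass $O_d(\ln^d(n)/n^2)$ outside $\{\pi\ge b/n^2\}$. So if we define
\begin{equation}\label{eq:trunc}
b_j=w_j\max\pi_j,\qquad K_j=\{w_j\pi_j\ge b_j/n^2\},\qquad h_j=w_j\pi_j\one_{K_j},
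\end{equation}
then each $h_j$ is an $R$-bump with $R=O_d(\ln^dn)$, and the total mass removed is $O_d(1/n)$.

Apply Lemma~\ref{lem:box} with $n_0=\lceil k/\eps\rceil+d$, and let $h=\sum_{j\in J}h_j$. Then
\begin{equation}\label{eq:h}
h\le G/4,\qquad\dhsq(f,h)\lesssim\dhsq(f,f_\theta)+\tO(\eps),\qquad\sum_{j\in J}b_j|P_j|\le R_1=\tO(1).
\end{equation}
Transport the atoms to every box $P$ by an affine map from $[0,1]^d$ onto $P$. Let $\cB$ consist of the whole space, together with the sets
\[
\{(x,y):x\in Q_a,\ a(x)\ge u,\ y\le\tau\},\qquad u\in[-1,1],\ \tau>0,
\]
over all transported atoms $a$. This family does not depend on $f_\theta$.

\begin{lemma}\label{lem:mix}
The function $h$ is $(\tO(k\eps^{-\alpha}),\tO(\eps))$-testable by $\cB$.
\end{lemma}
\begin{proof}
Let $g,U,\gamma,\nu$ be as in Definition~\ref{def:test}.

\emph{One atom.} For an atom $a$ and any $\sigma>0$, we have
\[
a=\int_{-1}^1\one_{Q_a\cap\{a\ge u\}}\,du-\one_{Q_a},\qquad\frac1{\max(g,\sigma)}=\int_\sigma^\infty\one_{g\le\tau}\,\frac{d\tau}{\tau^2}.
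\]
Each set $A=U\cap Q_a\cap\{a\ge u\}\cap\{g\le\tau\}$ is a test, and it has $g(A)\le\tau|Q_a|$. By \eqref{eq:close},
\begin{equation}\label{eq:atom}
\Big|\int_U\frac{a\,d(\nu-g)}{\max(g,\sigma)}\Big|\le3\int_\sigma^\infty\big(2\sqrt{\gamma\tau|Q_a|}+\gamma\big)\frac{d\tau}{\tau^2}=12\sqrt{\frac{\gamma|Q_a|}\sigma}+\frac{3\gamma}\sigma .
\end{equation}

\emph{One convex set.} Let $K\subseteq P_j$ be convex, and let $F\ge\one_K$ be given by Lemma~\ref{lem:convex}, transported to $P_j$. Then $\int_UFg/\max(g,\sigma)\le\int_UF\le|K\cap U|+O_d(\eps|P_j|)$. Applying \eqref{eq:atom} to each atom of $F$, we obtain
\begin{equation}\label{eq:set}
\int_{K\cap U}\frac{d\nu}{\max(g,\sigma)}\le\int_U\frac{F\,d\nu}{\max(g,\sigma)}\le|K\cap U|+\tO\left(\eps|P_j|+\sqrt{\frac{\eps^{1-\alpha}\gamma|P_j|}\sigma}+\frac{\eps^{-\alpha}\gamma}\sigma\right).
\end{equation}

\emph{One component.} Let $\sigma_j(s)=\frac13\max(s,b_j/n^2)$. If $0<s\le h_j(x)$, then $\sigma_j(s)\le h_j(x)/3$ by \eqref{eq:trunc}. Hence, pointwise,
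\[
\min(h_j/g,3)\le\int_0^{b_j}\frac{\one_{h_j\ge s}}{\max(g,\sigma_j(s))}\,ds .
\]
Each $\{h_j\ge s\}$ is a convex subset of $P_j$. Moreover, $\int_0^{b_j}\sigma_j^{-1/2}\lesssim\sqrt{b_j}$ and $\int_0^{b_j}\sigma_j^{-1}\lesssim\ln n$. Integrating \eqref{eq:set} over $s$ gives
\[
\int_U\min(h_j/g,3)\,d\nu\le h_j(U)+\tO\Big(\eps b_j|P_j|+\sqrt{\eps^{1-\alpha}\gamma\,b_j|P_j|}+\eps^{-\alpha}\gamma\Big).
\]

\emph{The mixture.} We have $\min(h/g,3)\le\sum_{j\in J}\min(h_j/g,3)$. Sum over $j$, using \eqref{eq:h}, Cauchy--Schwarz, and $\sqrt{k\eps^{1-\alpha}\gamma}\le\eps+k\eps^{-\alpha}\gamma$. This yields
\[
\int_U\min(h/g,3)\,d\nu-h(U)\le\tO(\eps+k\eps^{-\alpha}\gamma).
\]
Finally, $U$ is itself a test and $\nu(U)\le1$, so $g(U)-\nu(U)\le2\sqrt\gamma+\gamma\le\eps+2\eps^{-\alpha}\gamma$. Adding the last two inequalities proves \eqref{eq:test}.
\end{proof}

\subsection{Component 3: combining ingredients}\label{sec:combine}
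\begin{proof}[Proof of Theorem~\ref{thm:lc}]
There are at most $n_0^{d+1}\lesssim_dk^{d+1}n^2$ boxes, with $O_d(n^8)$ atoms each. The tests of one atom are given by two thresholds, so they cut out at most $(N+1)^2$ subsets from $N$ points, and these are easily listed. Hence $D$ and $\Lambda$ are $O_d(\ln n)$.

Run the algorithm of Theorem~\ref{thm:recipe} on a fresh batch, with $M=\tO(k\eps^{-\alpha})$. By \eqref{eq:h} and Lemma~\ref{lem:mix},
\[
\dhsq(f,\hat f_n)\lesssim\dhsq(f,f_\theta)+\tO\big(\eps+k\eps^{-\alpha}/n\big)=\dhsq(f,f_\theta)+\tO(\eps).
\]
Take $f_\theta$ within $1/n$ of the infimum. Each of $W$, $m$, $T$ and the number of atoms is at most $C_d(k^dn)^{O(1)}$, and therefore so is the running time.
\end{proof}

For $d=2$, the same proof gives the bound $(k/n)^{1/2}$ in Corollary~\ref{cor:more}(a).

\appendix

\section{Discussion}\label{app:disc}
We used two ways of certifying an estimate. Lemma~\ref{lem:piece} gives a parametric rate, but it needs disjoint pieces. Lemma~\ref{lem:mix} allows arbitrary overlaps, but it cannot give a rate better than $(k/n)^{1/2}$. For log-concave mixtures with $d\ge3$ this limitation costs nothing. For planar log-concave mixtures the statistical lower bound is $(k/n)^{2/3}$, and for Gaussian mixtures the natural target is $k/n$. We do not know whether these rates are attainable in polynomial time for all $k$ when $d\ge2$.

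We made no attempt to optimize the exponents in the running times. It would be interesting to know whether near-linear time is possible for fixed $k$, and whether the factor $k^{O(d)}$ in Theorem~\ref{thm:lc} is necessary.

\section{Details for planar log-concave mixtures}\label{app:plane}
Here and in Appendix~\ref{app:gauss}, we describe partitions up to their boundaries. To obtain exact partitions into cells, assign $x$ to the piece whose interior contains $x+(s,s^2,\dots,s^d)$ for all small $s>0$.

\begin{lemma}\label{lem:plane}
Let $d=2$ and $\eps\in[1/n,1/2]$. Every $f_\theta\in\LC_k$ is within squared Hellinger distance $\tO(\eps)$ of a density in $\mathcal P_{t,1}$, where $t=\tO(k^4\eps^{-1/2})$.
\end{lemma}

Taking $\eps=(k^4/n)^{2/3}$ and applying Theorem~\ref{thm:poly} gives the first bound in Corollary~\ref{cor:more}(a). The algorithm uses this estimator or the one of Section~\ref{sec:combine}, whichever has the smaller bound. To prove Lemma~\ref{lem:plane}, we handle the boundaries of level sets and their interiors separately.

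\begin{lemma}\label{lem:arch}
Let $K$ be a planar convex body. Any triangle containing a large enough neighborhood of $K$ has a partition $\mathcal T$ into $O(\eps^{-1/2})$ triangles with the following properties.
\begin{enumerate}
\item[(i)] Apart from \emph{boundary} triangles of total area at most $\eps|K|$, the interior of each triangle is contained in $K$ or disjoint from $K$.
\item[(ii)] Every line meets the interiors of $O(\ln(1/\eps))$ triangles.
\item[(iii)] For every convex body $K'$, we have $\sum_{S\in\mathcal T}|S\cap K'|^{1/3}\lesssim\ln(1/\eps)\,|K'|^{1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Archimedes' construction. Circumscribe a parallelogram of area $O(|K|)$ about $K$, and choose a contact point on each side. Cut the convex hull of the contact points, and the exterior of the parallelogram, into $O(1)$ triangles. At most four \emph{active} triangles remain. Each has a base joining two points of $\partial K$, and two legs lying on supporting lines. We discard degenerate triangles throughout.

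Consider an active triangle with base $ab$ and apex $c$. Let $e$ be a point of $K$ in it that is farthest from $ab$, and let the parallel to $ab$ through $e$ meet the legs at $a'$ and $b'$. This line supports $K$. The triangle $abe$ is inside $K$, the triangle $a'b'c$ is outside, and we declare $aa'e$ and $eb'b$ active. If $e$ has relative height $s$, these two triangles cover a fraction $s(1-s)\le1/4$ of their parent. After $\log_4(1/\eps)+O(1)$ rounds we stop, and the active triangles become the boundary triangles. This gives (i) and the bound on the size.

All but $O(1)$ triangles of $\mathcal T$ can be charged to an active triangle containing them, with at most two charges each. So it suffices to prove (ii) and (iii), without the logarithms, for the active triangles of one round.

Their legs lie on the boundary of one convex polygon circumscribed about $K$, and their apexes are distinct vertices of it. A line through the interior of an active triangle meets one of its legs, and it meets the boundary of the polygon in only two points. So it meets the interiors of at most four active triangles.

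For (iii), apply an affine map so that $K'\subseteq\Ball(1)$ and $|K'|\gtrsim1$, and consider the active triangles $S$ that meet $K'$. By the previous paragraph and Crofton's formula, the perimeters of the sets $S\cap\Ball(2)$ sum to $O(1)$. Thus only $O(1)$ of these triangles leave $\Ball(2)$, and they contribute $O(1)$. The others have perimeters $l_S$ and exterior apex angles $\omega_S$ with $\sum l_S\lesssim1$ and $\sum\omega_S\le2\pi$. Since $|S|\le l_S^2\omega_S$, H\"older's inequality gives $\sum|S|^{1/3}\lesssim1$.
\end{proof}

\begin{lemma}\label{lem:dudley}
Let $u_1,u_2$ be convex functions from the interior of a triangle $C$ to $[0,1]$, and let $m\ge1$. Then $C$ can be cut into $O(m\ln^2(1/\eps))$ triangles so that, except on triangles of total area $O(\eps|C|)$, the function $u_1-u_2$ is within $1/m$ of its affine interpolant at the vertices.
\end{lemma}
\begin{proof}
Let $\beta_0,\beta_1,\beta_2$ be barycentric coordinates, and cut along the lines $\beta_i=2^{-j}$ for $1\le j\le\lceil\log_2(1/\eps)\rceil$. This gives $O(\ln^2(1/\eps))$ convex polygons with at most six sides. Those that touch $\partial C$ have total area $O(\eps|C|)$; we triangulate them and make them the exceptions.

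On any other polygon we have $\beta_i\in[c_i,2c_i]$ for some $c_i>0$. Suppose $c_0$ is the largest. In the coordinates $(\beta_1/c_1,\beta_2/c_2)$, the polygon lies in $[1,2]^2$ and its $\frac14$-neighborhood lies in the interior of $C$. So $u=u_1+u_2$ has subgradients of norm $O(1)$ on the polygon.

We now follow \citet{dudley}. Among the pairs $(x,p)$ with $x$ in the polygon and $p\in\partial u(x)$, choose a maximal family whose points $x+p$ are $m^{-1/2}$-separated. It has $O(m)$ members. For any pair $(x,p)$, some member $(x',p')$ satisfies
\[
0\le u(x)-u(x')-\langle p',x-x'\rangle\le\langle p-p',x-x'\rangle\le\tfrac14|(x+p)-(x'+p')|^2\le1/m .
\]
So the maximum of $O(m)$ tangent planes lies below $u$ by at most $1/m$. By Euler's formula, its regions of linearity can be cut into $O(m)$ triangles. On each of them, the interpolant of $u$ exceeds $u$ by at most $1/m$. The interpolation errors of $u_1$ and $u_2$ are non-negative and add up to that of $u$, so their difference is at most $1/m$ in absolute value.
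\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plane}]
Truncate the components as in \eqref{eq:trunc}. Inside one large triangle, apply Lemma~\ref{lem:arch} to each of the $\tO(k)$ level sets $\{h_j\ge\max(2^{-i},n^{-2})\,b_j\}$, where $1\le i\le\lceil2\log_2n\rceil$. Overlay the resulting partitions, and triangulate each convex polygon of the overlay using its own vertices. Call the resulting family of triangles $\mathcal C$.

\emph{The overlay.} Near each of its vertices, a polygon of the overlay coincides with an intersection $S\cap S'$ of just two of the original triangles, possibly equal. Such an intersection has at most six vertices, and each of them determines at most one polygon in this way. A polygon has fewer triangles than vertices. So each $C\in\mathcal C$ can be charged to a pair with $C\subseteq S\cap S'$, with at most six charges per pair.

If the interiors of $S$ and $S'$ meet, then either $S\subseteq S'$ or an edge of $S'$ meets the interior of $S$. So (ii) gives $\#\mathcal C=\tO(k^2\eps^{-1/2})$. Applying (iii) twice for each pair of partitions gives
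\begin{equation}\label{eq:third}
\sum_{C\in\mathcal C}|C\cap K_j|^{1/3}\le\tO(k^2)\,|K_j|^{1/3}\qquad\text{for every }j .
\end{equation}

\emph{The approximation.} Set $h_j$ to zero on the boundary triangles of its own level sets, and let $h'$ be the sum of the resulting functions. Since $b_j|K_j|\le Rw_j$, this removes mass $\tO(\eps)$ in total.

On the interior of any $C\in\mathcal C$, each component either vanishes or takes values in $[\lambda,2\lambda]$ for some $0<\lambda\le b_j$. In the latter case, it equals $2\lambda e^{-u}=2\lambda(u+e^{-u})-2\lambda u$ for a convex $u$ with values in $[0,\ln2]$. Both terms are convex, because $s+e^{-s}$ is convex and increasing for $s\ge0$. Let $\lambda_C$ be the sum of these $\lambda$. On $C$, the function $h'$ takes values in $[\lambda_C,2\lambda_C]$, and it is a difference of convex functions with values in $[0,3\lambda_C]$. By \eqref{eq:third},
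\[
\Sigma:=\sum_C(\lambda_C|C|)^{1/3}\le\sum_j\sum_C(b_j|C\cap K_j|)^{1/3}\le\tO(k^2)\sum_jw_j^{1/3}\le\tO(k^{8/3}).
\]
On each $C$ with $\lambda_C>0$, apply Lemma~\ref{lem:dudley} with $m_C=\lceil(\lambda_C|C|)^{1/3}\sqrt{\Sigma/\eps}\,\rceil$. Let $q\ge0$ be the interpolant of $h'$ on the non-exceptional triangles, and zero elsewhere. Using $(\sqrt{h'}-\sqrt q)^2\le(h'-q)^2/h'$,
\[
\dhsq(h',q)\lesssim\eps+\sum_{C:\lambda_C>0}\frac{\lambda_C|C|}{m_C^2}\le2\eps .
\]
The exterior of the large triangle is a union of three cells. The total number of cells is therefore $\tO(\#\mathcal C+\Sigma^{3/2}\eps^{-1/2})=\tO(k^4\eps^{-1/2})$. Normalizing $q$ completes the proof.
\end{proof}

\section{Details for mixtures of Gaussians}\label{app:gauss}
\begin{proof}[Proof of Corollary~\ref{cor:more}(b)]
We need polynomials of degree $r=O(\ln n)$, which are too numerous to search over. Instead, we estimate one polynomial for each candidate cell in advance.

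\emph{Candidate cells.} Fix $f_\theta=\sum_jw_j\pi_j\in\mathcal G_k$. Truncate as in \eqref{eq:trunc}, and apply Lemma~\ref{lem:box} with $n_0=n$. The function $h=\sum_{j\in J}w_j\pi_j\one_{P_j}$ satisfies $h\le G/4$ and $\dhsq(f,h)\lesssim\dhsq(f,f_\theta)+\tO(k/n)$.

The box $P_j$ is convex, contains the ellipsoid $K_j$, and has volume $\tO(|K_j|)$. It therefore lies in an $\tO(1)$-dilate of $K_j$. So if we cut every box into a fine enough regular grid of $\tO(1)$ sub-boxes, then $\ln\pi_j$ varies by at most $\ln2$ on each sub-box of $P_j$.

Take a simplex $S_0$ with all boxes in its interior. Consider the grid hyperplanes of all boxes, together with the facet hyperplanes of $S_0$. A \emph{candidate} is a simplex whose vertices are vertices of this arrangement. There are $n^{O_d(1)}$ candidates. The bounded faces of an arrangement of $N$ hyperplanes can be triangulated with $O_d(N^d)$ simplices and no new vertices \citep[Chapter 6]{mat}. Applying this to the hyperplanes of $S_0$ and of the boxes $P_j$ partitions $S_0$ into $\tO(k^d)$ candidates.

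On the interior of each cell $C$ of this partition, $h$ takes values in $[\lambda_C,2\lambda_C]$ for some $\lambda_C\ge0$. By Taylor's theorem, it is also within $\lambda_C/n$ of a polynomial of degree $r$.

\emph{Candidate polynomials.} For each candidate $C$, let $(e_i)$ be an orthonormal basis for the polynomials of degree at most $r$ in $L^2(C)$. It has $\tO(1)$ elements. Markov's inequality $\|\nabla e\|_\infty\lesssim_dr^2\|e\|_\infty$ on the standard simplex implies that $\sup_Ce_i^2\le\tO(1)/|C|$. Using a second batch with empirical distribution $f_n'$, let $q_C=\sum_i(\int_Ce_i\,df_n')\,e_i$. Let $\bar q_C$ be $q_C$ clipped to $[0,G/4]$.

For a cell $C$ of the partition, let $\eta_C=\int_C(\sqrt f-\sqrt h)^2$. Call $C$ \emph{good} if $h(C)\ge1/n$ and $f(C)\le4h(C)$. Every other cell has $h(C)\le\eta_C+1/n$. On a good cell, Cauchy--Schwarz gives $(\int_C|f-h|)^2\le10\,\eta_Ch(C)$. Combining this with Bernstein's inequality and a union bound, with probability $1-\delta$ we have, for all good $C$ and all $i$,
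\[
\Big(\int_Ce_i\,d(f_n'-h)\Big)^2\le\tO(1)\,\frac{h(C)}{|C|}\Big(\eta_C+\frac1n\Big)\le\tO(\lambda_C)\Big(\eta_C+\frac1n\Big).
\]
Summing over $i$ and adding the Taylor error gives $\int_C(q_C-h)^2/\lambda_C\le\tO(\eta_C+1/n)$.

Let $h'$ equal $\bar q_C$ on the good cells, and zero elsewhere. Clipping only moves $q_C$ toward $h$, so $\dhsq(h,h')\le\tO(\dhsq(f,h)+k^d/n)$.

Let $\cB$ consist of the sets $\{x\in C,\ y<\tau\bar q_C(x)\}$ and $\{x\in C,\ y>\tau\bar q_C(x)\}$, over all candidates $C$ and all $\tau\ge0$. Then $D=O_d(\ln n)$, and the subsets that $\cB$ cuts out can be listed by sorting. By Lemma~\ref{lem:piece}, the function $h'\le G/4$ is $(\tO(k^d),2/n)$-testable. Theorem~\ref{thm:recipe}, run on a third batch, completes the proof.
\end{proof}

\section{The lower bound}\label{app:lower}
We check that for $d\ge2$ and $1\le k\le n$, every estimator has expected error $\gtrsim_d(k/n)^{2/(d+1)}$ on some $f\in\LC_k$. This is the standard spherical cap construction (e.g., \citealp{ks}), repeated $k$ times.

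Let $v=k/(4n)$. A ball of volume $1$ contains $N\gtrsim_dv^{-(d-1)/(d+1)}$ disjoint caps of volume $v$, where we may take $Nv\le1/2$. Take $k$ disjoint copies of this ball. For $\omega\in\{0,1\}^{kN}$, let $f_\omega$ be uniform on their union, with the caps indicated by $\omega$ removed. Each ball remains convex, so $f_\omega\in\LC_k$.

Changing one bit of $\omega$ changes $f_\omega$ by at most $2v/k=1/(2n)$ in total variation. So for uniformly random $\omega$, any guess of that bit from $n$ samples is wrong with probability at least $1/4$. Given an estimate $\hat f_n$, guess that a cap is present when its estimated mass is at least $v/(4k)$. The true mass is either $0$ or at least $v/k$, so each wrong guess contributes at least $v/(8k)$ to $\dhsq(f_\omega,\hat f_n)$. The expected error is therefore at least $Nv/32\gtrsim_d(k/n)^{2/(d+1)}$.

\end{document}
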